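\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rotating flows with no-slip walls]{The initial-boundary value problem for rapidly rotating Navier--Stokes flows with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a viscous fluid that adheres to walls rotating at a large rate $\Omega$. Greenspan's formal theory predicts that, whatever the shape of the container, the motion relative to the walls dies out within a time of order $\Omega^{-1/2}$. First, we prove this law for every bounded Lipschitz container. It holds in the energy norm for the linearized equations and each fixed datum. It holds in time average, in a negative Sobolev norm, for all Leray--Hopf solutions with data of size $O(\Omega^{1/2})$. The time scale is optimal. Secondly, we prove that fast rotation yields global strong solutions for arbitrarily large $H^1$ data in a half-space or a slab with no-slip boundary. The proofs combine a global relation in the sense of Fokas, a hidden estimate for the unknown wall traces, oscillatory integrals, and a multiplier identity.
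\end{abstract}

\keywords{rotating fluids; Navier--Stokes--Coriolis equations; spin-down; Ekman layer; global relation; hidden trace estimate; Strichartz estimates; global wellposedness}
\subjclass[2020]{35Q30, 76U05, 76D03, 76D10, 35B40}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this article is the decay and the global regularity of solutions of the Navier--Stokes equations in a rotating domain $D\subset\R^3$:
\begin{align}
&u_t+\kappa\,u\cdot\nabla u-\Delta u+\Omega\,e_3\times u+\nabla p=0,\quad (x,t)\in D\times(0,\infty),\label{ns1}\\
&\dv u=0,\quad (x,t)\in D\times(0,\infty),\label{ns2}\\
&u(x,t)=0,\quad (x,t)\in\partial D\times(0,\infty),\label{ns3}\\
&u(x,0)=u_0(x),\quad x\in D.\label{ns4}
\end{align}
Here $u$ is the velocity relative to the walls and $\Omega\ge1$. We take $\kappa=1$ for the full system and $\kappa=0$ for its linearization. The viscosity is normalized, so that $1/\Omega$ is the Ekman number and $\|u_0\|_{L^2}/\Omega$ is the Rossby number. The domain will always be of one of two kinds:
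\begin{itemize}
\item[(a1)] a bounded domain whose boundary is locally a Lipschitz graph (a \emph{container}),
\item[(a2)] a half-space, or a slab between two parallel planes, at any inclination to $e_3$.
\end{itemize}

The Coriolis force does no work, so the energy identity gives a decay rate that is independent of $\Omega$. Experiments show a much faster adjustment to rigid rotation. Greenspan and Howard \cite{GH} explained this by the action of the Ekman boundary layers and found the \emph{spin-down time} $\Omega^{-1/2}$. Greenspan \cite{G65,G68} extended the theory to containers of general shape. His argument is formal. It expands the solution in inviscid normal modes and attaches a boundary layer to each mode.

Both steps can fail. The boundary layer degenerates at critical latitudes and along vertical walls. Moreover, inviscid waves may focus on attractors instead of forming smooth modes \cite{RGV,CSR}. Rigorous work has therefore concentrated on special geometries: horizontal planes \cite{GM,Mas,CDGG}, small or rough perturbations of them \cite{Mas,GV}, upright cylinders \cite{BDG}, and special topographies with well-prepared data \cite{CFG}. The last part of \cite{CDGG} discusses the difficulties of other geometries. The relaxation criterion of \cite{CKRZ} suggests fast decay in general, but supplies no rate. To our knowledge, the spin-down law for a general container has remained open, even for $\kappa=0$.

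A second question is whether fast rotation prevents singularities. This is known on tori \cite{BMN} and in $\R^3$ \cite{CDGG,IT}. These proofs use the fact that the Coriolis operator commutes with derivatives, which is false in the presence of a wall. For the no-slip half-space, local solvability was established in \cite{GIMMS} and the stability of the Ekman spiral at small Reynolds number in \cite{HHMS}. We know of no global regularity theorem for large data in that setting.

We approach both questions with a scheme that Özsarı and Yolcu \cite{OY} used for the biharmonic Schrödinger equation on the half-line. They start from the global relation of Fokas \cite{Fok}, which expresses the solution through the free evolution and its boundary traces. They read Strichartz estimates off the resulting formula by oscillatory integral theory. Their global theory then rests on hidden bounds for the traces that are not prescribed, obtained with control theoretic multipliers. In \cite{OY}, symmetries of the dispersion relation remove the unknown traces from the formula. A general container offers no such symmetry, so we estimate the unknown traces inside the formula itself.

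\subsection{Main results}
Let $\mathcal V$ be the space of smooth solenoidal fields with compact support in $D$. Let $H$ and $V$ be its closures in $L^2$ and $H^1$. Their elements are extended by zero to $\R^3$, where they remain solenoidal. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and inner product, and $\|\cdot\|_r$ for the $L^r$ norm. Spaces are complexified when necessary. Constants depend only on $D$.

Let $P$ be the orthogonal projection onto $H$ and let $A$ be the Stokes operator. We set
\[
Ju=e_3\times u,\qquad L=PJ,\qquad S(t)=e^{-t(A+\Omega L)}.
\]
The operator $\Lambda=iL$ is self-adjoint on $H$ with norm at most one, and $S$ is a contraction semigroup. By a \emph{Leray--Hopf solution} we mean a weak solution in $C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$ such that
\begin{equation}\label{energy}
\|u(t)\|^2+2\int_s^t\|\nabla u\|^2\,dt'\le\|u(s)\|^2
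\end{equation}
for $s=0$, for almost every $s>0$, and for all $t\ge s$. When $\kappa=0$, this solution is $S(t)u_0$.

Our first theorem gives the spin-down law for the large scales of the nonlinear flow.

\begin{thm}[Spin-down I]\label{thmA}
Assume (a1). Every Leray--Hopf solution of \eqref{ns1}--\eqref{ns4} satisfies, for all $t>0$,
\begin{equation}\label{mainA}
\frac1t\int_0^t\|u(t')\|_{H^{-9}(\R^3)}\,dt'\le C\|u_0\|\left(\frac1{(\Omega^{1/2}t)^{1/2}}+\frac{\kappa\|u_0\|}{\Omega t}\right).
\end{equation}
\end{thm}

\begin{rem}
Suppose that $\|u_0\|\le\beta\Omega^{1/2}$. This is the customary regime of Ekman layer theory, in which the turnover time and the spin-down time are comparable. At $t=T\Omega^{-1/2}$, the right hand side of \eqref{mainA} is at most $C\|u_0\|(T^{-1/2}+\beta/T)$. No smallness of $\beta$ is required. Interpolation with \eqref{energy} gives the same time scale in every negative Sobolev norm.
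\end{rem}

Next, we turn to the energy. For $0<\delta<1$, let $\Pi_\delta$ be the spectral projection of $\Lambda$ onto $\{\sigma:1-\sigma^2<\delta\}$.

\begin{thm}[Spin-down II]\label{thmB}
Assume (a1) and let $u_0\in H$.
\begin{itemize}
\item[(i)] For all $T>0$ and $0<\delta<1$,
\begin{equation}\label{mainB}
\limsup_{\Omega\to\infty}\|S(T\Omega^{-1/2})u_0\|\le2e^{-c\delta T}\|u_0\|+\|\Pi_\delta u_0\|.
\end{equation}
Moreover, $\Pi_\delta u_0\to0$ as $\delta\to0$. Hence the left hand side tends to zero as $T\to\infty$.
\item[(ii)] Every Leray--Hopf solution satisfies $\|u(t)\|\le Ce^{-c\mu t}\|u_0\|$, where
\[
\mu=\Omega^{1/4}\ \text{ if }\kappa=0,\qquad \mu=\min\big\{\Omega^{1/4},(\Omega/\|u_0\|)^{1/5}\big\}\ \text{ if }\kappa=1.
\]
\end{itemize}
\end{thm}

The time scale $\Omega^{-1/2}$ cannot be shortened, and part (i) cannot be made uniform in the datum.

\begin{thm}[Optimality]\label{thmC}
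Let $\Omega$ be sufficiently large.
\begin{itemize}
\item[(i)] Let $D$ be a container that is invariant under rotations about the $x_3$-axis. Let $u_0=\alpha\,e_3\times x$ with $0<\alpha\le c\,\Omega^{1/2}$. Then every Leray--Hopf solution retains at least half of its angular momentum $\la u,e_3\times x\ra$ for $t\le c\,\Omega^{-1/2}$.
\item[(ii)] If $D=\{x_1^2+x_2^2<1,\ 0<x_3<\pi\}$, then $\|S(t)\|_{H\to H}\ge\frac12$ for $t\le c\,\Omega^{-1/3}$.
\end{itemize}
\end{thm}

Finally, we answer the regularity question for flat walls. We denote by $\nabla_\parallel$ the gradient along the wall.

\begin{thm}[Global wellposedness]\label{thmD}
Assume (a2), $\kappa=1$ and $u_0\in V$. There is $C=C(D)$ such that, if
\[
\Omega\ge C\big(1+\|u_0\|+\|\nabla_\parallel u_0\|\big)^{900},
\]
then \eqref{ns1}--\eqref{ns4} has a unique solution $u\in C([0,\infty);V)\cap L^2_{\rm loc}([0,\infty);H^2(D))$.
\end{thm}

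\begin{rem}
The effect of the wall is visible in the enstrophy identity. For $\kappa=0$, it reads
\[
\frac12\frac d{dt}\|\nabla u\|^2+\|Au\|^2=-\Omega\int_{\partial D}(n\times\curl u)\cdot Lu\,dS .
\]
Neither trace on the right is prescribed, and their product carries the factor $\Omega$. Thus the usual $H^1$ theory does not even give a local existence time that is independent of $\Omega$.
\end{rem}

\begin{rem}
We do not prove global regularity for curved walls. For $\kappa=1$ we reach the time scale $\Omega^{-1/2}$ in weak norms only, and the energy is controlled at the slower rate of Theorem \ref{thmB}(ii). The best exponent of decay in operator norm that is valid for all containers lies in $[\frac14,\frac13]$, and we do not determine it. The numbers $9$ and $900$ have not been optimized.
\end{rem}

\subsection{Orientation}
The proofs are divided into the following steps.
\subsubsection*{Step 1 - Representation formula.} We pair the solution with free inertial waves on $\R^3$. The resulting relation contains the wall pressure, whose natural size is $\Omega$. We show that the wall contributes only $O(\Omega^{3/4})$.
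\subsubsection*{Step 2 - Cauchy problem.} We prove a Strichartz estimate and a local decay estimate for the free waves.
\subsubsection*{Step 3 - Strichartz estimates.} We transfer the free Strichartz estimate to flat no-slip domains through the formula of Step 1.
\subsubsection*{Step 4 - Multiplier estimates.} A Rellich type multiplier bounds the energy by the dissipation at each time frequency. This gives the linear spin-down law.
\subsubsection*{Step 5 - Nonlinear spin-down.} We insert the quadratic term as a source in Steps 1 and 4. Two explicit test fields show optimality.
\subsubsection*{Step 6 - Global wellposedness.} We combine Step 3 with energy estimates for tangential derivatives, in which no trace appears.

\section{Linear model}
In this section we study the forced problem
\begin{equation}\label{lin}
u_t-\Delta u+\Omega Ju+\nabla p=-\dv F
\end{equation}
together with \eqref{ns2}--\eqref{ns4}. Here $F\in L^1_{\rm loc}([0,\infty);L^2(D))$ is a symmetric matrix field. A weak solution is a field $u\in C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$ with $u(0)=u_0$ and
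\begin{equation}\label{weak}
\frac d{dt}\la u,w\ra=\la u,w_t\ra-\Omega\la Ju,w\ra-\la\nabla u-F,\nabla w\ra
\end{equation}
for all $w\in C^1([0,\infty);V)$. A Leray--Hopf solution is a weak solution with $F=\kappa\,u\otimes u$.

Throughout, we put
\[
\ell=\Omega^{-1/2},\qquad d(x)=\operatorname{dist}(x,\R^3\setminus D),\qquad D_h=\{x\in D:d(x)<h\}.
\]
Under (a1), the Lipschitz character of the boundary and Hardy's inequality give
\begin{equation}\label{hardy}
|D_h|\lesssim h,\qquad \|v\|_{L^2(D_h)}\lesssim h\|\nabla v\|,\qquad\|v\|\lesssim\|\nabla v\|,\qquad v\in H_0^1(D).
\end{equation}
Under (a2), the one dimensional Sobolev inequality in the normal variable gives
\begin{equation}\label{flat}
\|f\|_{L^2(D_h)}^2\lesssim h\|f\|\|\nabla f\|,\qquad f\in H^1(\R^3).
\end{equation}

\subsection{Representation formula}
Let $B=\curl(-\Delta)^{-1}$ be the Biot--Savart operator on $\R^3$, and let $L_0=-B\partial_3$. The operator $\curl B$ is the orthogonal projection onto solenoidal fields. The operator $L_0$ is bounded and skew-adjoint. For solenoidal $v$ we have
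\begin{equation}\label{curlJ}
\curl Jv=\curl L_0v=-\partial_3v .
\end{equation}
We call $\varphi(t)=e^{-\Omega tL_0}\varphi_0$ a \emph{free wave} if $\varphi_0\in H^3(\R^3)$ is solenoidal. By \eqref{curlJ}, a free wave satisfies $\curl\varphi_t=\Omega\partial_3\varphi$.

If $u$ is smooth and $F=0$, integration by parts over $D$ gives the global relation
\[
\frac d{dt}\la u,\curl\varphi\ra=-\la\nabla u,\nabla\curl\varphi\ra+\int_{\partial D}(\partial_nu-pn)\cdot\curl\varphi\,dS .
\]
We need a version for weak solutions, with a bound on the unknown traces. Following an idea of Kato \cite{Kato}, we spread the traces over a thin layer. Let $\chi$ be the convolution of the indicator function of $\{d>3\ell/4\}$ with a radial mollifier supported in a ball of radius $\ell/4$. Then $\chi=0$ for $d\le\ell/2$, $\chi=1$ for $d\ge\ell$, and $|\nabla^j\chi|\lesssim\ell^{-j}$. We set $\eta=1-\chi$.

\begin{lem}[Hidden trace estimate]\label{lemGR}
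Let $u$ be a weak solution of \eqref{lin} and let $\varphi$ be a free wave. Then
\begin{equation}\label{GR}
\frac d{dt}\la u,\curl(\chi\varphi)\ra=-\la\nabla u-F,\nabla\curl\varphi\ra+\mathcal W,
\end{equation}
where
\begin{equation}\label{wall}
|\mathcal W|\lesssim\Omega\int_{D_\ell}\big(|\nabla u|+|F|\big)[\varphi]\,dx,\qquad
[\varphi]:=|\varphi|+\ell|\nabla\varphi|+\ell^2|\nabla^2\varphi|+\ell^2|\varphi_t| .
\end{equation}
\end{lem}

\begin{proof}
Approximating $\varphi$ in $H^2$ by test functions shows that $w=\curl(\chi\varphi)$ is admissible in \eqref{weak}. By \eqref{curlJ}, the first two terms on the right hand side of \eqref{weak} add up to
\[
\la\curl u,\chi\varphi_t\ra+\Omega\la\partial_3u,\chi\varphi\ra .
\]
The no-slip condition means that $u(t)\in H^1(\R^3)$ for almost every $t$. Hence the same expression with $\chi$ replaced by $1$ equals $\la u,\curl\varphi_t-\Omega\partial_3\varphi\ra=0$. Therefore \eqref{GR} holds with
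\[
\mathcal W=-\la\curl u,\eta\varphi_t\ra-\Omega\la\partial_3u,\eta\varphi\ra+\la\nabla u-F,\nabla\curl(\eta\varphi)\ra .
\]
Each integrand vanishes outside $D_\ell$. Since $\ell^{-2}=\Omega$, we obtain \eqref{wall}.
\end{proof}

\subsection{Cauchy problem}
We use the unitary Fourier transform and write $\xi=(\xi',\xi_3)$. Let $\pi_\pm(\xi)$ be the eigenprojections of the matrix $v\mapsto|\xi|^{-1}\xi\times v$ for the eigenvalues $\pm i$. They are smooth away from the origin and homogeneous of degree zero. For solenoidal $f$,
\begin{equation}\label{free}
e^{sL_0}f(x)=(2\pi)^{-3/2}\sum_\pm\int e^{ix\cdot\xi\pm is\xi_3/|\xi|}\,\pi_\pm(\xi)\hat f(\xi)\,d\xi .
\end{equation}
We will use the identities
\begin{equation}\label{phase}
\partial_{\xi_3}\frac{\xi_3}{|\xi|}=\frac{|\xi'|^2}{|\xi|^3},\qquad
\partial_{\xi_3}^2\frac{\xi_3}{|\xi|}=-\frac{3|\xi'|^2\xi_3}{|\xi|^5}.
\end{equation}
Stronger forms of the next lemma are known \cite{CDGG,IT}. We include the short proof of the form we need.

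\begin{lem}\label{lemfree}
If $f$ is solenoidal and $\hat f$ is supported in $N/2\le|\xi|\le2N$, then
\[
\|e^{sL_0}f\|_{L^9_s(\R;L^6)}\lesssim N\|f\| .
\]
\end{lem}

\begin{proof}
By scaling in $x$, we may take $N=1$. Let $a$ be smooth and supported in $|\xi|<4$. Consider
\[
K(x,s)=\int e^{ix\cdot\xi\pm is\xi_3/|\xi|}a(\xi)\,d\xi .
\]
The region $|\xi_3|\le\gamma$ contributes $O(\gamma)$. On each of the intervals $\gamma\le\pm\xi_3\le4$, and for $|\xi'|\le4$, the second $\xi_3$-derivative of the phase has modulus at least $c|s||\xi'|^2\gamma$. Van der Corput's lemma \cite[Chapter VIII]{Stein} bounds the $\xi_3$-integral by $C(|s|\gamma)^{-1/2}|\xi'|^{-1}$, which is integrable over $|\xi'|\le4$. The choice $\gamma=|s|^{-1/3}$ gives $|K|\lesssim|s|^{-1/3}$.

By interpolation with the $L^2$ bound, convolution with $K(\cdot,s)$ maps $L^{6/5}$ to $L^6$ with norm $O(|s|^{-2/9})$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality complete the proof.
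\end{proof}

Waves with $\xi'=0$ do not travel, and this limits local decay. In a container we can remove them by changing the datum outside $D$.

\begin{lem}[Local decay]\label{lemloc}
Assume (a1) and let $\|\phi\|_{H^9(\R^3)}\le1$. There is a solenoidal field $\Psi_0\in H^3(\R^3)$ such that $\la v,\curl\Psi_0\ra=\la v,\phi\ra$ for all $v\in H$, and such that $\Psi(s)=e^{sL_0}\Psi_0$ satisfies
\begin{equation}\label{locdec}
\|\Psi(s)\|_{C^2(\overline D)}+\|\partial_s\Psi(s)\|_{C(\overline D)}\lesssim(1+|s|)^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Fix $\zeta\in C_c^\infty(\R^3)$ equal to one on $\overline D$, and fix $b$ larger than the diameter of its support. Put $\phi_1=\zeta\phi$ and
\[
\tilde\phi=\sum_{j=0}^4(-1)^j\binom4j\phi_1(\cdot-jbe_1),\qquad\Psi_0=B\tilde\phi .
\]
Then $\tilde\phi=\phi$ on $D$, which gives the first assertion. The Fourier transform of $\tilde\phi$ is $(1-e^{-ib\xi_1})^4\hat\phi_1$. By \eqref{free}, each derivative in \eqref{locdec} is a sum of integrals
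\[
\int e^{\pm is\xi_3/|\xi|}\,(1-e^{-ib\xi_1})^4\,e^{ix\cdot\xi}a(\xi)\hat\phi_1(\xi)\,d\xi ,
\]
where $a$ is smooth away from the origin and homogeneous of degree $-1$, $0$ or $1$. These integrals are uniformly bounded.

For $\xi'\neq0$ we integrate by parts twice in $\xi_3$, using \eqref{phase}. This bounds the integral by
\[
s^{-2}\int\frac{|1-e^{-ib\xi_1}|^4}{|\xi'|^4}\,\Big|\partial_{\xi_3}\Big(|\xi|^3\partial_{\xi_3}\big(|\xi|^3e^{ix\cdot\xi}a\,\hat\phi_1\big)\Big)\Big|\,d\xi .
\]
The quotient is at most $b^4$. For $x\in\overline D$, the remaining factor is at most $C(1+|\xi|)^7\sum_{j\le2}|\partial_{\xi_3}^j\hat\phi_1|$. Its integral is bounded by the Cauchy--Schwarz inequality, because $\|x_3^j\phi_1\|_{H^9}\lesssim1$.
\end{proof}

\subsection{Strichartz estimates}
In this subsection we assume (a2). The anisotropic Sobolev inequality $\|f\|_6\lesssim\prod_j\|\partial_jf\|^{1/3}$ holds in every orthonormal frame. In particular,
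\begin{equation}\label{aniso}
\|f\|_6^4\lesssim\|\nabla_\parallel f\|^{8/3}\|\nabla f\|^{4/3}\le\|\nabla_\parallel f\|^2\|\nabla f\|^2,\qquad f\in H^1(\R^3).
\end{equation}

\begin{lem}\label{lemStr}
Let $u_0\in V$ and $R=\|u_0\|+\|\nabla_\parallel u_0\|$. Then
\[
\|S(t)u_0\|_{L^4(0,\infty;L^6)}\lesssim\Omega^{-1/300}R .
\]
\end{lem}

\begin{proof}
Let $u=S(t)u_0$. Let $P_N$, $N\in2^{\mathbb Z}$, be the Littlewood--Paley projections on $\R^3$.

\emph{Low frequencies.} Fix $N\le\Omega^{1/2}$ and put $\varepsilon=(\ell N)^{1/2}\le1$. Define $m=BP_N(\chi\curl u)$, so that $P_Nu-m=BP_N(\eta\curl u)$. By \eqref{flat}, we have $\|BP_N\phi\|_{L^2(D_\ell)}\lesssim\varepsilon N^{-1}\|\phi\|$. Duality gives
\begin{equation}\label{mbound}
N\|P_Nu-m\|\lesssim\varepsilon\|\nabla u\|,\qquad N\|m\|\lesssim\|\nabla u\| .
\end{equation}

We apply Lemma \ref{lemGR} to $\varphi(t)=e^{-\Omega tL_0}BP_N\phi$ with $\|\phi\|=1$. The quantity differentiated in \eqref{GR} is then $\la e^{\Omega tL_0}m,\phi\ra$. By \eqref{flat}, $\|[\varphi]\|_{L^2(D_\ell)}\lesssim\varepsilon/N$. The interior term is $O(N\|\nabla u\|)$, and $N=\Omega\varepsilon^4/N\le\Omega\varepsilon/N$. Hence $e^{\Omega tL_0}m$ is absolutely continuous in $L^2$, and we obtain the representation
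\begin{equation}\label{rep}
m(t)=e^{-\Omega(t-t_0)L_0}m(t_0)+\int_{t_0}^te^{-\Omega(t-t')L_0}g(t')\,dt',\qquad N\|g\|\lesssim\Omega\varepsilon\|\nabla u\| .
\end{equation}
Both $m$ and $g$ are solenoidal and have frequencies in $[N/2,2N]$.

As in \cite{BGT}, we use this formula on short intervals and then sum. Let $I\subset(0,\infty)$ have length $(\Omega\varepsilon)^{-1}$. By \eqref{mbound}, we can choose $t_0\in I$ with $N\|m(t_0)\|\lesssim|I|^{-1/2}\|\nabla u\|_{L^2(I;L^2)}$. The quantity $N\|g\|_{L^1(I;L^2)}$ obeys the same bound. Hölder's inequality, Minkowski's inequality and Lemma \ref{lemfree} give
\[
\|m\|_{L^2(I;L^6)}\le|I|^{\frac12-\frac19}\|m\|_{L^9(I;L^6)}\lesssim(\Omega|I|)^{-\frac19}\|\nabla u\|_{L^2(I;L^2)}=\varepsilon^{\frac19}\|\nabla u\|_{L^2(I;L^2)} .
\]
We sum the squares over a partition of $(0,\infty)$. With \eqref{mbound}, Bernstein's inequality and \eqref{energy}, this yields
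\[
\|P_Nu\|_{L^2L^6}\lesssim(N^2/\Omega)^{1/36}R .
\]
We also have $\|P_Nu\|_{L^\infty L^6}\lesssim NR$. Interpolating and summing over $N\le K$, we find
\begin{equation}\label{low}
\|P_{\le K}u\|_{L^4L^6}\lesssim K^{19/36}\Omega^{-1/72}R,\qquad K\le\Omega^{1/2}.
\end{equation}

\emph{High frequencies.} Translations along the wall commute with $S(t)$. Hence each tangential derivative of $u$ also satisfies \eqref{energy}. Consequently,
\[
\|\nabla_\parallel P_{>K}u\|\lesssim\min\{R,K^{-1}\|\nabla\nabla_\parallel u\|\}.
\]
The first inequality in \eqref{aniso} now gives
\begin{equation}\label{high}
\int_0^\infty\|P_{>K}u\|_6^4\,dt\lesssim R^2K^{-2/3}\int_0^\infty\|\nabla\nabla_\parallel u\|^{2/3}\|\nabla u\|^{4/3}\,dt\lesssim K^{-2/3}R^4 .
\end{equation}
The lemma follows from \eqref{low} and \eqref{high}, with $K$ the largest dyadic number not exceeding $\Omega^{1/50}$.
\end{proof}

\subsection{Multiplier estimates}
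For the rest of this section we assume (a1). We first recall a smoothing operator that preserves both constraints. The construction is the one in \cite{EG}.

\begin{lem}\label{lemsm}
Write $\|f\|_{(h)}=\|(1-h^2\Delta)f\|$. There is $h_0\in(0,1]$ with the following property. For $0<h\le h_0$ and $U\in V$, there exists $W\in\mathcal V$ such that
\[
\|W\|_{(h)}\lesssim\|U\|,\qquad\|\nabla W\|_{(h)}\lesssim\|\nabla U\|,\qquad\|W-U\|\lesssim h\|\nabla U\| .
\]
\end{lem}

\begin{proof}
Glue the inward axes of the Lipschitz charts by a partition of unity to obtain a field $X\in C_c^\infty(\R^3)$. For small $h$, the map $\Phi(x)=x+hX(x)$ is a diffeomorphism of $\R^3$. The interior cone condition gives $d\ge ch$ on $\Phi(\overline D)$.

Define the Piola transform $\tilde U$ by $\tilde U\circ\Phi=(\det\Phi')^{-1}\Phi'U$. It is solenoidal and supported in $\Phi(\overline D)$. Since $\Phi$ differs from the identity by $O(h)$ in $C^2$, we have
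\[
\|\tilde U\|\lesssim\|U\|,\qquad\|\nabla\tilde U\|\lesssim\|U\|_{H^1},\qquad\|\tilde U-U\|\lesssim h\|U\|_{H^1}.
\]
Let $W$ be the mollification of $\tilde U$ at scale $ch/2$, and use \eqref{hardy}.
\end{proof}

For a distribution $f$ on $D$, set
\[
\|f\|_*=\sup\{|\la f,w\ra|:w\in\mathcal V,\ \|w\|_{(h)}\le1\}.
\]
This is the norm of $f$ in the dual of a Hilbert space.

Our multiplier is $\curl(x_3U)$. It corresponds to the first vertical moment of the helicity. The choice reflects the classical fact that the sign of the helicity of an inertial wave decides whether it travels up or down \cite{Mof}.

\begin{lem}\label{lemmult}
Let $U\in V$, $\sigma\in\R$ and $0<h\le h_0$. Put $M=i\sigma+J$ and $\rho=\|\nabla U\|+h^{-1}\|MU\|_*$. Then
\begin{equation}\label{mult}
\min\{1,|1-\sigma^2|\}\,\|U\|^2\lesssim h\rho^2,\qquad\|U\|^2\lesssim h^{1/2}\rho^2 .
\end{equation}
\end{lem}

\begin{proof}
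Let $W$ be given by Lemma \ref{lemsm}. Then
\begin{equation}\label{testW}
|\la MU,W\ra|\lesssim h\rho\|U\|,\qquad\|W-U\|\lesssim h\rho .
\end{equation}
Suppose first that $|\sigma|\ge2$. Dividing the identity $i\sigma\la U,W\ra=\la MU,W\ra-\la JU,W\ra$ by $\sigma$, we get $\|U\|^2\le\frac12\|U\|^2+Ch\rho\|U\|$. Thus $\|U\|\lesssim h\rho$, and \eqref{mult} follows.

Now let $|\sigma|\le2$. By \eqref{testW} and \eqref{hardy},
\begin{equation}\label{MUU}
|\la MU,U\ra|\lesssim h\rho\|U\|\lesssim h\rho^2 .
\end{equation}
Since $\curl(x_3U)=x_3\curl U+JU$, integration by parts gives
\[
2\im\la\curl U,x_3U\ra=-\im\la JU,U\ra,\qquad-2\re\la\partial_3U,x_3U\ra=\|U\|^2 .
\]
By \eqref{curlJ}, $\curl MU=i\sigma\curl U-\partial_3U$. Therefore
\begin{equation}\label{rellich}
2\re\la\curl MU,x_3U\ra=\|U\|^2+\sigma\im\la JU,U\ra=(1-\sigma^2)\|U\|^2+\sigma\im\la MU,U\ra .
\end{equation}
On the other hand,
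\[
\la\curl MU,x_3U\ra=\la MU,\curl(x_3W)\ra+\la\curl MU,x_3(U-W)\ra .
\]
The field $\curl(x_3W)$ belongs to $\mathcal V$, and $\|\curl(x_3W)\|_{(h)}\lesssim\rho$. Moreover, $\|\curl MU\|\lesssim\rho$. So both terms are $O(h\rho^2)$. Together with \eqref{MUU} and \eqref{rellich}, this gives
\begin{equation}\label{gap}
|1-\sigma^2|\,\|U\|^2\lesssim h\rho^2 ,
\end{equation}
which proves the first inequality.

For the second, note that $\xi\cdot\hat U=0$. Hence $\hat U\times\overline{\hat U}$ is parallel to $\xi$, and
\begin{equation}\label{polar}
|\la JU,U\ra|\le\int\frac{|\xi_3|}{|\xi|}|\hat U|^2\,d\xi .
\end{equation}
This holds for every $U\in H$. By \eqref{polar}, \eqref{MUU} and \eqref{gap},
\[
\frac12\int\frac{|\xi'|^2}{|\xi|^2}|\hat U|^2\,d\xi\le\|U\|^2-|\la JU,U\ra|\le(1-|\sigma|)\|U\|^2+|\la MU,U\ra|\lesssim h\rho^2 .
\]
Since $D$ is bounded, the Cauchy--Schwarz inequality on horizontal slices gives $\int_{|\xi'|\le r}|\hat U|^2d\xi\le Cr^2\|U\|^2$. Fixing a small $r$, we conclude that
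\[
\|U\|^2\lesssim\int|\xi'||\hat U|^2\,d\xi\le\left(\int\frac{|\xi'|^2}{|\xi|^2}|\hat U|^2\,d\xi\right)^{1/2}\|\nabla U\|\lesssim h^{1/2}\rho^2 .\qedhere
\]
\end{proof}

We now apply this estimate at each time frequency.

\begin{lem}\label{lemtime}
Let $\ell\le h\le h_0$. Let $u$ be a weak solution of \eqref{lin} for which
\[
\mathcal E:=\sup_{t\ge0}\|u(t)\|^2+\int_0^\infty\Big(\|\nabla u\|^2+(h\Omega)^{-2}\|\dv F\|_*^2\Big)dt<\infty .
\]
Put $\theta(t)=\min\{1,t/h^2\}$ for $t\ge0$ and $\theta(t)=0$ for $t<0$. Let $U(\tau)$ be the Fourier transform in time of $\theta u$. Then
\begin{equation}\label{time}
\int_\R\min\Big\{1,\Big|1-\frac{\tau^2}{\Omega^2}\Big|\Big\}\|U(\tau)\|^2\,d\tau\lesssim h\,\mathcal E,\qquad\int_0^\infty\|u\|^2\,dt\lesssim h^{1/2}\mathcal E .
\end{equation}
\end{lem}

\begin{proof}
As functionals on $\mathcal V$,
\[
(\Omega^{-1}\partial_t+J)(\theta u)=\Omega^{-1}\big(\theta'u+\theta\Delta u-\theta\dv F\big).
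\]
The Fourier transform of the left hand side is $MU(\tau)$ with $\sigma=\tau/\Omega$. We have $\|\Delta u\|_*\le h^{-1}\|\nabla u\|$, $\int|\theta'|^2dt=h^{-2}$, and $h^2\Omega\ge1$. Plancherel's theorem therefore gives $\int\rho(\tau)^2d\tau\lesssim\mathcal E$, where $\rho(\tau)$ is the quantity of Lemma \ref{lemmult} for $U(\tau)$. It remains to integrate \eqref{mult} in $\tau$. The interval $(0,h^2)$ adds at most $h^2\mathcal E$ to the second integral in \eqref{time}.
\end{proof}

\subsection{Spin-down of the energy}
We prove Theorem \ref{thmB}(i). If $\Lambda U=\pm U$, then $|\la JU,U\ra|=\|U\|^2$, and \eqref{polar} forces $U=0$. Thus $\pm1$ are not eigenvalues of $\Lambda$, and $\Pi_\delta\to0$ strongly.

Since $S(t)$ is a contraction, it suffices to prove \eqref{mainB} when $\Pi_\delta u_0=0$. Put
\[
u(t)=S(t)u_0,\qquad y(T)=\limsup_{\Omega\to\infty}\|u(T\ell)\| .
\]
Choose $G\in C_c^\infty(\R)$ with $0\le G\le1$, equal to one on $\{1-\sigma^2\ge\delta\}$ and supported in $\{1-\sigma^2\ge\delta/2\}$. Write $G(\sigma)=\int k(s)e^{i\sigma s}ds$, where $k$ is a Schwartz function. Then
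\begin{equation}\label{reprod}
\int k(s)e^{is\Lambda}u_0\,ds=G(\Lambda)u_0=u_0 .
\end{equation}

Fix $0\le T_1<T_2$ and put $t_j=T_j\ell$. For large $\Omega$, we apply Lemma \ref{lemtime} with $h=\ell$ and $F=0$ to $u(t_1+\cdot)$. Set
\[
\tilde u(t)=\theta(t-t_1)u(t),\qquad v(t)=\int k(s)\,\tilde u(t+s/\Omega)\,ds .
\]
The Fourier transform of $v$ is that of $\tilde u$ multiplied by $G(\tau/\Omega)$. By \eqref{time},
\begin{equation}\label{filt}
\int_\R\|v\|^2\,dt\lesssim\delta^{-1}\ell\,\|u(t_1)\|^2 .
\end{equation}

We next compare $v$ with $u$. Fix $b>0$ and let $\varepsilon_b=\|u_0\|\int_{|s|>b}|k|\,ds$. If $t\ge t_1+(b+1)/\Omega$ and $|s|\le b$, then
\[
\tilde u(t+s/\Omega)=S(t-b/\Omega)\,S\big((b+s)/\Omega\big)u_0 .
\]
For all such $t$, it follows that
\begin{equation}\label{compare}
\|v(t)-u(t)\|\le\Big\|\int_{-b}^bk(s)S\big((b+s)/\Omega\big)u_0\,ds-S(b/\Omega)u_0\Big\|+\varepsilon_b .
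\end{equation}
The operators $\Omega^{-1}A+L$ converge to the bounded operator $L$ on the dense domain of $A$. By the Trotter--Kato theorem, $S(s/\Omega)\to e^{-sL}=e^{is\Lambda}$ strongly, locally uniformly in $s\ge0$. In view of \eqref{reprod}, the upper limit of the right hand side of \eqref{compare} is at most $2\varepsilon_b$.

Now take the quadratic mean over $t_1+(b+1)/\Omega\le t\le t_2$. On this interval $\|u(t)\|\ge\|u(t_2)\|$, and its length is $(T_2-T_1+o(1))\ell$. Using \eqref{filt}, and letting first $\Omega\to\infty$ and then $b\to\infty$, we obtain
\[
y(T_2)\le C\big(\delta(T_2-T_1)\big)^{-1/2}y(T_1).
\]
Hence the nonincreasing function $y$ is at least halved on every interval of length $4C^2/\delta$. Since $y(0)=\|u_0\|$, this proves \eqref{mainB}.

\section{Nonlinear model}
\subsection{Spin-down of Leray--Hopf solutions}
Assume (a1). Let $u$ be a Leray--Hopf solution and take $F=\kappa\,u\otimes u$.

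\subsubsection*{Large scales}
We prove Theorem \ref{thmA}. Fix $t$ with $u(t)\in V$ and $\phi$ with $\|\phi\|_{H^9}\le1$. Let $\Psi$ be given by Lemma \ref{lemloc}. Then $\varphi(t')=\Psi(\Omega(t-t'))$ is a free wave. By \eqref{locdec},
\[
[\varphi]+|\nabla^2\varphi|\lesssim\big(1+\Omega(t-t')\big)^{-2}\quad\text{on }D,\qquad 0\le t'\le t .
\]
By \eqref{hardy},
\[
\int_D\big(|\nabla u|+|F|\big)dx+\Omega\int_{D_\ell}\big(|\nabla u|+|F|\big)dx\lesssim\Omega\ell^{1/2}\|\nabla u\|+\kappa\|\nabla u\|^2 .
\]
At the two ends of the time interval we have
\begin{align*}
\big|\la u(t),\phi\ra-\la u(t),\curl(\chi\varphi(t))\ra\big|&=|\la\curl u(t),\eta\Psi_0\ra|\lesssim\ell^{1/2}\|\nabla u(t)\|,\\
|\la u_0,\curl(\chi\varphi(0))\ra|&\lesssim\ell^{-1/2}(1+\Omega t)^{-2}\|u_0\| .
\end{align*}
We integrate \eqref{GR} over $(0,t)$ and take the supremum over $\phi$. For almost every $t$, this gives
\[
\|u(t)\|_{H^{-9}}\lesssim\ell^{1/2}\|\nabla u(t)\|+\frac{\ell^{-1/2}\|u_0\|}{(1+\Omega t)^2}
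+\int_0^t\frac{\Omega\ell^{1/2}\|\nabla u(t')\|+\kappa\|\nabla u(t')\|^2}{(1+\Omega(t-t'))^2}\,dt' .
\]
Note that $\int_0^t(1+\Omega t')^{-2}dt'\le\min\{t,\ell^2\}\le\ell\,t^{1/2}$. One more integration in time, followed by \eqref{energy}, yields
\[
\int_0^t\|u\|_{H^{-9}}\,dt'\lesssim(\ell t)^{1/2}\|u_0\|+\kappa\,\Omega^{-1}\|u_0\|^2 .
\]
Dividing by $t$, we obtain \eqref{mainA}.

\subsubsection*{Energy}
We prove Theorem \ref{thmB}(ii). Let
\[
h=\mu^{-2}=\max\big\{\ell,(\kappa\|u_0\|/\Omega)^{2/5}\big\}.
\]
Sobolev's inequality and scaling give $\|w\|_\infty\lesssim h^{-3/2}\|w\|_{(h)}$. Therefore
\[
\|\dv F\|_*\lesssim\kappa h^{-3/2}\|u\cdot\nabla u\|_1\le\kappa h^{-3/2}\|u_0\|\|\nabla u\|\le h\Omega\|\nabla u\| .
\]
Let $s$ be a time from which \eqref{energy} holds. If $h\le h_0$, Lemma \ref{lemtime} applied to $u(s+\cdot)$ gives
\begin{equation}\label{tail}
Q(s):=\int_s^\infty\|u\|^2\,dt\le C\mu^{-1}\|u(s)\|^2 .
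\end{equation}
If $h>h_0$, then $\mu\lesssim1$, and \eqref{tail} follows from \eqref{hardy} and \eqref{energy}.

Thus $Q'\le-c\mu Q$ almost everywhere, and $Q(s)\le C\mu^{-1}e^{-c\mu s}\|u_0\|^2$. For $t\ge1/\mu$, \eqref{energy} gives $\mu^{-1}\|u(t)\|^2\le Q(t-1/\mu)$. For $t\le1/\mu$, we have $\|u(t)\|\le\|u_0\|$. The proof of Theorem \ref{thmB} is complete.

\subsection{Optimality}
We prove Theorem \ref{thmC}.

\subsubsection*{Containers of revolution}
Let $Y=e_3\times x$. The cut-off $\chi$ is axisymmetric, so $W=\chi Y$ belongs to $\mathcal V$. By \eqref{hardy},
\[
\|W-Y\|_{L^2(D)}\lesssim\ell^{1/2},\qquad\|\nabla W\|\lesssim\ell^{-1/2}.
\]
In particular, $u_0=\alpha Y|_D$ lies in $H$. Since $JY$ is a gradient, $\la Ju,W\ra=-\la Ju,\eta Y\ra$. By \eqref{hardy}, this is $O(\ell^{3/2}\|\nabla u\|)$. Since $\nabla Y$ is antisymmetric,
\[
|\la u\otimes u,\nabla W\ra|=\Big|\int(u\cdot\nabla\chi)(u\cdot Y)\,dx\Big|\lesssim\ell\|\nabla u\|^2 .
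\]
Thus \eqref{weak} gives $|\frac d{dt}\la u,W\ra|\lesssim\ell^{-1/2}\|\nabla u\|+\ell\|\nabla u\|^2$. Using \eqref{energy}, we find
\[
|\la u(t)-u_0,Y\ra|\lesssim\alpha\big(\ell^{1/2}+(t/\ell)^{1/2}+\alpha\ell\big).
\]
As $\la u_0,Y\ra=\alpha\|Y\|_{L^2(D)}^2$, part (i) follows.

\subsubsection*{The cylinder}
We truncate one of Kelvin's inviscid modes \cite{G68}. Let $\mathsf J_0,\mathsf J_1$ be the Bessel functions, and let $a$ be the first positive zero of $\mathsf J_1$. Put $k=\lceil\Omega^{1/6}\rceil$, $\sigma=k(k^2+a^2)^{-1/2}$ and $M=i\sigma+J$. In cylindrical coordinates, with $\mathcal Df=(rf)'/r$, define for $f=f(r)$ and $g=g(x_3)$
\[
W[f,g]=-fg'\big(e_r+i\sigma^{-1}e_\vartheta\big)+(\mathcal Df)\,g\,e_3 .
\]
This field is solenoidal, and
\begin{equation}\label{MW}
MW[f,g]=i\sigma\big(a^2k^{-2}fg'\,e_r+(\mathcal Df)\,g\,e_3\big).
\end{equation}
For $f_0=\mathsf J_1(ar)$ and $g_0=k^{-1}\sin kx_3$, the field \eqref{MW} is the gradient of $-i\sigma ak^{-2}\mathsf J_0(ar)\cos kx_3$.

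Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,\frac12]$ and $\zeta=1$ on $[1,\infty)$. Set
\[
f=f_0\,\zeta\big(k^3(1-r)\big),\qquad g=g_0\,\zeta(k^2x_3)\,\zeta\big(k^2(\pi-x_3)\big),\qquad W=W[f,g]\in\mathcal V .
\]
Since $f_0(1)=g_0(0)=g_0(\pi)=0$, we have
\[
|f|+|f'|+|\mathcal Df|+k|g|+|g'|+k^2|g-g_0|\lesssim1,\qquad\|(\mathcal Df)'\|_{L^2}\lesssim k^{3/2},\qquad\|g''\|_{L^2}\lesssim k .
\]
It follows that $\|W\|\simeq1$ and $\|\nabla W\|\lesssim k$ for large $k$.

Up to a gradient, $MW=MW[f-f_0,g]+MW[f_0,g-g_0]$. By \eqref{MW}, the first field is $O(k^{-1})$ and vanishes outside $D_{k^{-3}}$. The second is $O(k^{-2})$ and vanishes outside $D_{k^{-2}}$. For $v\in V$, \eqref{hardy} gives
\[
\Omega|\la v,MW\ra|\lesssim k^6\big(k^{-1}k^{-9/2}+k^{-2}k^{-3}\big)\|\nabla v\|\lesssim k\|\nabla v\| .
\]
Let $u=S(t)W$. Since $M$ is skew-adjoint,
\[
\Big|\frac d{dt}\Big(e^{-i\Omega\sigma t}\la u,W\ra\Big)\Big|=\big|\Omega\la u,MW\ra-\la\nabla u,\nabla W\ra\big|\lesssim k\|\nabla u\| .
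\]
By \eqref{energy}, $\|u(t)\|\ge\|W\|-Ckt^{1/2}$. This proves part (ii), because complexification does not change the norm of $S(t)$.

\subsection{Global wellposedness}
We now assume (a2) and $\kappa=1$, and prove Theorem \ref{thmD}. As in the whole space \cite{CDGG}, we compare the solution with the linear flow. Put $R=\|u_0\|+\|\nabla_\parallel u_0\|$.

\subsubsection*{Local solutions}
We use two classical facts about uniformly smooth domains \cite{Hey,Sohr}. First, $\|\nabla^2v\|\lesssim\|Av\|+\|\nabla v\|$ on the domain of $A$. Secondly, each $u_0\in V$ generates a unique maximal solution
\[
u\in C([0,T^*);V)\cap L^2_{\rm loc}([0,T^*);H^2(D))\cap H^1_{\rm loc}([0,T^*);H),
\]
and $\|\nabla u(t)\|$ is unbounded if $T^*<\infty$. The bounded term $\Omega Lu$ does not affect this construction, although the existence time now depends on $\Omega$.

Testing the equation with $Au$ gives
\[
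\frac12\frac d{dt}\|\nabla u\|^2+\|Au\|^2\le\big(\Omega\|u\|+\|u\|_6\|\nabla u\|_3\big)\|Au\| .
\]
Since $\|\nabla u\|_3^2\lesssim\|\nabla u\|(\|Au\|+\|\nabla u\|)$, we get
\[
\frac d{dt}\|\nabla u\|^2\lesssim\Omega^2R^2+(1+\|u\|_6^4)\|\nabla u\|^2 .
\]
By Gronwall's inequality, it suffices to bound $Z(t):=\int_0^t\|u\|_6^4\,dt'$ on $[0,T^*)$.

\subsubsection*{Estimates}
Suppose that $Z(T)\le1$ for some $T<T^*$. Let $w$ be a derivative of $u$ along the wall. Difference quotients show that $w\in L^2(0,T;V)$, that $w_t\in L^2(0,T;V')$, and that $w$ solves the differentiated equation. In its energy identity the Coriolis term vanishes:
\[
\frac12\frac d{dt}\|w\|^2+\|\nabla w\|^2=\la w\cdot\nabla w,u\ra\lesssim\|w\|^{1/2}\|\nabla w\|^{3/2}\|u\|_6 .
\]
Hence $\frac d{dt}\|w\|^2\lesssim\|u\|_6^4\|w\|^2$, and
\begin{equation}\label{tang}
\sup_{0\le t\le T}\|\nabla_\parallel u(t)\|\lesssim R .
\end{equation}

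Let $z=S(t)u_0$, $v=u-z$ and $\gamma=\|z\|_{L^4(0,\infty;L^6)}$. Then $v(0)=0$ and
\[
\frac12\frac d{dt}\|v\|^2+\|\nabla v\|^2=-\la u\cdot\nabla u,v\ra=\la u\cdot\nabla v,z\ra\le\|u\|_3\|\nabla v\|\|z\|_6 .
\]
By \eqref{energy}, $\int_0^T\|u\|_3^4\,dt\lesssim\int_0^T\|u\|^2\|\nabla u\|^2\,dt\lesssim R^4$. Therefore
\[
\int_0^T\|\nabla v\|^2\,dt\le\int_0^T\|u\|_3^2\|z\|_6^2\,dt\lesssim R^2\gamma^2 .
\]
The bound \eqref{tang} also holds for $z$, and hence for $v$. By \eqref{aniso}, we get $\int_0^T\|v\|_6^4\,dt\lesssim R^4\gamma^2$. Lemma \ref{lemStr} now gives
\[
Z(T)\lesssim\gamma^4+R^4\gamma^2\lesssim(1+R)^6\,\Omega^{-1/150},
\]
with a constant that is independent of $T$ and $\Omega$. If $\Omega\ge C(1+R)^{900}$ with $C$ large, then $Z(T)\le\frac12$. Since $Z$ is continuous and $Z(0)=0$, we conclude that $Z\le\frac12$ on $[0,T^*)$. Therefore $T^*=\infty$, and Theorem \ref{thmD} is proved.

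\end{document}
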